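\documentclass[10pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Bbig}{Big}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\shf}{\mathcal F}
\newcommand{\shi}{\mathcal I}
\newcommand{\ha}{\widehat h}
\newcommand{\ph}{\widehat\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\NS}{N^1(X)_{\RR}}
\newcommand{\norm}[1]{\|#1\|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
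\newtheorem*{example*}{Example}

\begin{document}

\title{Differentiability of Asymptotic Cohomological Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the optimal regularity of asymptotic cohomological
functions on the cone of big divisors. We show that in every cohomological
degree they are differentiable there with locally Lipschitz differential, and
we compute the differential. We also describe how differentiability fails on
the rest of the N\'eron--Severi space.

Let $X$ be an irreducible complex projective variety of dimension $n$, and $D$
a Cartier divisor on $X$. K\"uronya \cite{Kur} introduced the invariants
\[
\ha^i(X,D)=\limsup_{m\to\infty}\frac{h^i(X,\OO_X(mD))}{m^n/n!}
\qquad (0\le i\le n),
\]
of which $\ha^0$ is the volume. His main theorem says that they depend only on
the numerical class of $D$ and define homogeneous, locally Lipschitz functions
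on $\NS$. The Lipschitz estimate was later carried over to divisorial classes
on compact complex manifolds by Demailly \cite{Dem}, and the theory was
extended to projective schemes over any field in \cite{BGJKM}.

For the volume much more is known. Boucksom, Favre and Jonsson \cite{BFJ}, and
Lazarsfeld and Musta\c t\u a \cite{LM}, proved that it is of class $C^1$ on
the big cone $\Bbig(X)$, with partial derivatives given by restricted volumes.
Recently Cao and Tosatti \cite{CT} improved $C^1$ to $C^{1,1}$; see \cite{Tos}
for the K\"ahler case. These results rely on positive intersection products or
on Okounkov bodies, tools which are specific to $H^0$. In intermediate degrees
there are explicit formulas on surfaces, abelian varieties, flag varieties and
toric varieties \cite{Kur,HKP}, but for arbitrary $X$ we know of no regularity
statement beyond the Lipschitz estimate.

Fix a norm on $\NS$. For a big class $\xi$, let $\delta(\xi)$ be its distance
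from the boundary of the big cone. Our main result, Theorem \ref{main}, is the
following.

\begin{theorem*}[Differentiability of asymptotic cohomological functions]
For every $0\le i\le n$ the function $\ha^i$ is continuously differentiable on
$\Bbig(X)$. There is a constant $C$, depending only on $X$ and the norm, such
that
\[
\norm{d\ha^i_{\xi+\eta}-d\ha^i_\xi}\ \le\
C\,\frac{\norm{\xi}^{n-1}}{\delta(\xi)}\,\norm{\eta}
\]
whenever $\xi$ is big and $\norm{\eta}<\delta(\xi)$.
\end{theorem*}

By duality the same holds on $-\Bbig(X)$. The theorem is sharp in three
respects. For every $n\ge2$ and $0\le i\le n-1$, the function $\ha^i$ can fail
to be twice differentiable at a big class. For every $n$ and $i$, it can fail
to be differentiable outside $\pm\Bbig(X)$. Finally, the order $1/\delta(\xi)$
of the Lipschitz constant near the boundary is attained on a rational surface.

The differential has a cohomological meaning. If $E\subset X$ is a reduced and
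irreducible Cartier divisor, write $h^i(X|E,D)$ for the rank of the
restriction map $H^i(X,\OO_X(D))\to H^i(E,\OO_E(D))$. In Corollary
\ref{restricted} we obtain the following; its case $i=0$ is the formula of
\cite{BFJ,LM}.

\begin{corollary*}
If $D$ is big, the limits
$\ha^i(X|E,D)=\lim_m (n-1)!\,h^i(X|E,mD)/m^{n-1}$ exist, and
\[
\frac{d}{dt}\Big|_{t=0}\ha^i(X,D+tE)
=n\left(\ha^i(X|E,D)+\ha^{i-1}(X|E,D)-\ha^{i-1}(E,D|_E)\right).
\]
\end{corollary*}

The Lipschitz estimate can be improved at all other classes as well (Theorem
\ref{everywhere}).

\begin{theorem*}[Behaviour at arbitrary classes]
For every $i$ and every $\xi\in\NS$ there are linear forms
$\gamma^+_\xi,\gamma^-_\xi$ on $\NS$ such that
\[
\ha^i(X,\xi\pm\eps)=\ha^i(X,\xi)\pm\gamma^\pm_\xi(\eps)+o(\norm{\eps})
\]
as $\eps\to0$ through pseudoeffective classes. The jump
$\gamma^+_\xi-\gamma^-_\xi$ is nonnegative on pseudoeffective classes and
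vanishes on $\xi$. It is zero if and only if $\ha^i$ is differentiable at
$\xi$, and this is the case outside a countable union of Lipschitz
hypersurfaces. Moreover, the second derivatives of $\ha^i$ are Radon measures
on $\NS$, and $\ha^i$ has a second order Taylor expansion at almost every
class.
\end{theorem*}

For smooth $X$, the duality theorem of \cite{BDPP} identifies the jump with an
element of the closed cone of movable curves. Thus a corner of any $\ha^i$ at
$\xi$ produces a nonzero movable class on which $\xi$ has degree zero.

\begin{example*}
Both kinds of behaviour are visible on the blow-up of $\PP^2$ at a point. Let
$L$ be the pull-back of a line and $E$ the exceptional curve. For $x>0$ one
has
\[
\ha^1(X,xL+yE)=
\begin{cases}
y^2 & \text{if } y\ge0,\\
0 & \text{if } -x\le y\le0,\\
y^2-x^2 & \text{if } y\le -x.
\end{cases}
\]
The wall $y=0$ lies inside the big cone, and only the second derivative jumps
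there. The wall $y=-x$ bounds the big cone. Across it the differential jumps
by intersection with $2x(L-E)$, a multiple of the class of the ruling.
\end{example*}

The proofs have two ingredients. The first is the Koszul complex of an
arbitrary effective divisor and a general very ample one. It shows that, up to
a controlled error, the derivative of $\ha^i$ in an ample direction increases
in all pseudoeffective directions. For $i=0$ this corresponds to the
monotonicity of positive intersection products \cite{BFJ}. The second is the
familiar principle that a monotone homogeneous function on an open cone is
locally Lipschitz. To combine them we need the upper limit defining $\ha^i$ to
be a limit. Since this is listed as open in \cite{Li}, we include a proof; it
is the only place where characteristic zero matters.

One natural question is not settled here. We do not know whether $\ha^i$ is
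locally the sum of a convex and a smooth function on all of $\NS$. Outside
$\pm\Bbig(X)$ we obtain such convexity only along lines in nef directions.

Section 2 fixes notation and recalls what we use from \cite{Kur}. The examples
showing sharpness are in Section 3. Section 4 contains the estimates for
ordinary cohomology, from which the results above are derived in Section 5.
The existence of the limit and a statement about homogeneous functions are
proved in Section 6.

\section{Basic properties}

Throughout, $X$ is a reduced and irreducible complex projective variety of
dimension $n$. On a curve one has $\ha^0=\max\{\deg,0\}$ and
$\ha^1=\max\{-\deg,0\}$, so we assume $n\ge2$. Divisors are Cartier, and
$h^i(Y,D)$ stands for $\dim H^i(Y,\OO_Y(D))$. Cohomology in negative degrees
is zero. The big cone is an open convex cone which contains the ample cone and
does not contain $0$; its closure is the pseudoeffective cone
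\cite[Section 2.2.B]{Laz}.

We fix a norm on $\NS$ and a very ample divisor $H$ such that $H+\eta$ is
ample whenever $\norm{\eta}\le1$. For a function $f$ of divisors or of classes
we put $\Delta_\eta f(\xi)=f(\xi+\eta)-f(\xi)$, so that
\[
\Delta_\eps\Delta_\alpha f(\xi)
=f(\xi+\eps+\alpha)-f(\xi+\eps)-f(\xi+\alpha)+f(\xi).
\]

\begin{theorem}[{\cite[Theorem 5.1, Corollaries 5.3 and 2.11]{Kur}}]
\label{known}
The invariants $\ha^i$ depend only on numerical classes. They extend to
continuous functions on $\NS$ which are positively homogeneous of degree $n$,
satisfy $\ha^i(X,\xi)=\ha^{n-i}(X,-\xi)$, and obey an estimate
\begin{equation}\label{lip}
|\ha^i(X,\xi)-\ha^i(X,\eta)|
\le C\max\{\norm{\xi},\norm{\eta}\}^{n-1}\norm{\xi-\eta}.
\end{equation}
\end{theorem}

We also use that, for fixed divisors $D$ and $M$,
\begin{equation}\label{perturb}
h^i(X,mD+M)=h^i(X,mD)+O(m^{n-1}).
\end{equation}
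This follows by writing $M$ as a difference of effective divisors; see the
proof of \cite[Proposition 2.5]{Kur}.

It is convenient to treat the truncated Euler characteristics of the
holomorphic Morse inequalities \cite{Dem} alongside the individual cohomology
groups.

\begin{definition}
For a coherent sheaf $\shf$ put
$h^{\le i}(\shf)=\sum_{j\le i}(-1)^{i-j}h^j(\shf)$, so that
$h^i=h^{\le i}+h^{\le i-1}$. Define $\ha^{\le i}$ from the $\ha^j$ in the same
way. The letter $\varphi$ will denote any one of the functions
$D\mapsto h^i(X,D)$ or $D\mapsto h^{\le i}(X,D)$, and $\ph$ the corresponding
function $\ha^i$ or $\ha^{\le i}$ on $\NS$.
\end{definition}

If $0\to\shf'\to\shf\to\shf''\to0$ is exact, cutting off the long exact
sequence gives
\begin{equation}\label{subadd}
h^{\le i}(\shf)=h^{\le i}(\shf')+h^{\le i}(\shf'')
-\rank\left(H^i(\shf'')\to H^{i+1}(\shf')\right).
\end{equation}
For a closed subscheme $Y\subset X$, let $h^i(X|Y,D)$ be the rank of
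$H^i(X,D)\to H^i(Y,D)$. The connecting map out of $H^i(Y,D)$ has rank
$h^i(Y,D)-h^i(X|Y,D)$, so \eqref{subadd} becomes
\begin{equation}\label{restr}
h^{\le i}(X,D)-h^{\le i}(\shi_Y(D))=h^i(X|Y,D)-h^{\le i-1}(Y,D).
\end{equation}

\section{Examples}

The three examples of this section show that the region, the order of
smoothness and the constant in Theorem \ref{main} cannot be improved in
general.

\subsection{Products of lines}
Let $X=(\PP^1)^n$. By the K\"unneth formula, the value of $\ha^i$ at the class
$(a_1,\dots,a_n)$ is $n!\,|a_1\cdots a_n|$ if exactly $i$ of the $a_j$ are
negative, and is zero otherwise. Hence each $\ha^i$, $0\le i\le n$, has a
corner along an open part of the hyperplane $a_1=0$. For $i=0,1$ such corners
occur on the boundary of the big cone.

\subsection{Projective bundles}
Let $X=\PP(\OO\oplus\OO(1,\dots,1))$ over $(\PP^1)^{n-1}$, with projection
$\pi$ and tautological class $T$. Put $\xi_a=2T+\pi^*(a_1,\dots,a_{n-1})$.
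When $ma$ is integral,
\[
H^i(X,m\xi_a)=\bigoplus_{t=0}^{2m}
H^i\left((\PP^1)^{n-1},\OO(ma_1+t,\dots,ma_{n-1}+t)\right).
\]
It follows that
\[
\ha^i(X,\xi_a)=n!\int_{J_i}\prod_{j=1}^{n-1}|a_j+t|\,dt,
\]
where $J_i$ is the set of $t\in[0,2]$ for which exactly $i$ of the numbers
$a_j+t$ are negative.

Given $1\le i\le n-1$, take $a_1=s$ with $|s|<1$, let $i-1$ of the remaining
coordinates be $-1$, and let the others be $1$. These classes have positive
volume, so they are big. For $s\ge0$ we get $\ha^i=0$, while for $s<0$
\[
\ha^i(X,\xi_a)=n!\int_0^{|s|}(|s|-t)(1-t)^{i-1}(1+t)^{n-1-i}\,dt
=\frac{n!}{2}s^2+O(|s|^3).
\]
So $\ha^i$ is not twice differentiable at $s=0$. On the segment chosen for
$i=1$, the difference $\ha^0-\ha^1$ is a polynomial in $s$, so $\ha^0$ is not
twice differentiable either. The remaining function $\ha^n$ vanishes on the
big cone of every variety, by duality.

\subsection{Surfaces with infinitely many negative curves}
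Let $X$ be the blow-up of $\PP^2$ at nine very general points. It contains
infinitely many $(-1)$-curves $N$, and their degrees $e=(H\cdot N)$ are
unbounded. The Hodge index theorem gives $\norm{N}=O(e)$.

The class $\xi=H+eN$ is nef and big, with $(\xi\cdot N)=0$. Since $\xi-H=eN$
is effective but not big, $1\le\delta(\xi)\le\norm{H}$. The norm $\norm{\xi}$
is comparable to $e^2$, so the rays through these classes approach the
boundary of the big cone.

For $s\ge0$ the class $\xi+sH$ is nef. For $-1<s<0$ its Zariski decomposition
is $(1+s)\xi+|s|eN$. On big classes $\ha^1$ is minus the self-intersection of
the negative part \cite[Proposition 3.6]{Kur}. Therefore $\ha^1(X,\xi+sH)$
equals $0$ for $s\ge0$ and $e^2s^2$ for $-1<s<0$. In the latter range
\[
\left|d\ha^1_{\xi+sH}(H)-d\ha^1_\xi(H)\right|=2e^2|s|
\ \ge\ c\,\frac{\norm{\xi}}{\delta(\xi)}\,\norm{sH},
\]
with $c>0$ independent of $N$.

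\section{Cohomological estimates}

We bound the second differences of $\varphi$ from below by the cohomology of a
subscheme of codimension two. These subschemes will not lie in a bounded
family, so we first need a bound for their cohomology whose leading term
depends only on the degree.

Choose sections $x_0,\dots,x_n$ of $\OO_X(H)$ without common zeros. For
$k\ge1$, the Koszul complex of $x_0^k,\dots,x_n^k$,
\[
0\to\OO_X\to\OO_X(kH)^{\oplus(n+1)}\to\OO_X(2kH)^{\oplus\binom{n+1}{2}}
\to\dots\to\OO_X((n+1)kH)\to0,
\]
is exact and locally split. It therefore stays exact on any closed subscheme
$Z$, and after twisting by any divisor $B$. If the sheaves $\OO_Z(B+lkH)$,
$1\le l\le n+1$, have no higher cohomology, we get an acyclic resolution of
$\OO_Z(B)$, and hence
\begin{equation}\label{koszul}
\sum_j h^j(Z,B)\ \le\ \sum_{l=1}^{n+1}\binom{n+1}{l}\,\chi(Z,B+lkH).
\end{equation}

\begin{lemma}\label{degree}
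Put $c_n=2^{n+1}(n+2)^n$. For every closed subscheme $Z\subseteq X$ of
dimension $d$ there is a constant $C_Z$ such that
\[
\sum_j h^j(Z,B)\ \le\ c_n\,(H^d\cdot Z)\,r^d+C_Z\,r^{d-1}
\]
for all $r\ge1$ and all divisors $B$ on $X$ with $\norm{B}\le r$.
\end{lemma}

\begin{proof}
By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, there is $k_0\ge0$
such that $\OO_Z(k_0H+P)$ has no higher cohomology for any nef divisor $P$.
Set $k=\lceil r\rceil+k_0$. The divisors $\lceil r\rceil H\pm B$ are ample by
the choice of $H$, so \eqref{koszul} applies.

The Euler characteristic $\chi(Z,M)$ depends only on the numerical class of
$M$. It is a polynomial of degree at most $d$ in this class, with degree $d$
part $(M^d\cdot Z)/d!$ \cite{Kle}. For $M=B+lkH$ with $1\le l\le n+1$, both
$M$ and $(n+2)kH-M$ are nef. Thus
\[
\chi(Z,M)\le (n+2)^dk^d\,(H^d\cdot Z)+O(k^{d-1}),
\]
where the implied constant does not depend on $B$ or $r$. Since
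$k\le r+k_0+1$, the lemma follows.
\end{proof}

\begin{proposition}[Basic estimate]\label{basic}
Let $E$ be a nonzero effective divisor and $A$ a very ample divisor on $X$.
There is a constant $C_{E,A}$ such that
\[
\Delta_E\Delta_A\varphi(B)\ \ge\
-c_n\,(E\cdot A\cdot H^{n-2})\,r^{n-2}-C_{E,A}\,r^{n-3}
\]
for all $r\ge1$ and all divisors $B$ with $\norm{B+E+A}\le r$.
\end{proposition}

\begin{proof}
Replace $A$ by a member of $|A|$ containing no associated point of $E$, and
let $Z=E\cap A$. Then $\dim Z=n-2$ and
$(H^{n-2}\cdot Z)=(E\cdot A\cdot H^{n-2})$. Local equations of $E$ and $A$
form a regular sequence at each point of $Z$. With $B'=B+E+A$ we therefore
have an exact sequence
\[
0\to\OO_X(B)\to\OO_X(B+E)\oplus\OO_X(B+A)\to\shi_Z(B')\to0.
\]
By \eqref{subadd} and \eqref{restr},
\begin{align*}
h^{\le i}(X,B+E)+h^{\le i}(X,B+A)
&\le h^{\le i}(X,B)+h^{\le i}(\shi_Z(B'))\\
&\le h^{\le i}(X,B)+h^{\le i}(X,B')+h^{\le i-1}(Z,B').
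\end{align*}
This says that $\Delta_E\Delta_Ah^{\le i}(B)\ge-h^{\le i-1}(Z,B')$. Adding the
inequalities for $i$ and $i-1$ gives
$\Delta_E\Delta_Ah^i(B)\ge-h^{i-1}(Z,B')$. In both cases
$\Delta_E\Delta_A\varphi(B)\ge-\sum_jh^j(Z,B')$, and Lemma \ref{degree}
applies.
\end{proof}

It is essential for what follows that no positivity is required of $E$, which
may be rigid, reducible or nonreduced.

\section{Differentiability of asymptotic cohomological functions}

We now come to the main result. Recall that $\delta(\xi)$ is the distance from
a big class $\xi$ to the boundary of $\Bbig(X)$.

\begin{theorem}[Differentiability of asymptotic cohomological functions]
\label{main}
Let $X$ be an irreducible complex projective variety of dimension $n$, and let
$\ph$ be one of the functions $\ha^i$ or $\ha^{\le i}$. Then $\ph$ is
continuously differentiable on $\Bbig(X)$. There is a constant $C$, depending
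only on $X$ and the norm, such that
\[
\norm{d\ph_{\xi+\eta}-d\ph_\xi}\ \le\
C\,\frac{\norm{\xi}^{n-1}}{\delta(\xi)}\,\norm{\eta}
\]
for all big $\xi$ and all $\eta$ with $\norm{\eta}<\delta(\xi)$.
\end{theorem}

Integrating along a segment, and using the duality in Theorem \ref{known}, we
obtain the second order counterpart of \eqref{lip}.

\begin{corollary}
Every $\ha^i$ is locally of class $C^{1,1}$ on $\Bbig(X)\cup-\Bbig(X)$. For
$\xi$ and $\eta$ as in the theorem,
\[
\left|\ha^i(X,\xi+\eta)-\ha^i(X,\xi)-d\ha^i_\xi(\eta)\right|\ \le\
C\,\frac{\norm{\xi}^{n-1}}{\delta(\xi)}\,\norm{\eta}^2.
\]
\end{corollary}

We divide the proof of Theorem \ref{main} into three statements.

\medskip\noindent
\textbf{Claim A} (Convergence).
{\em For every divisor $D$ one has $\ph(D)=\lim_m n!\,\varphi(mD)/m^n$.}

\medskip\noindent
\textbf{Claim B} (Lower bound for second differences).
{\em Let $\xi$ be an arbitrary, $\eps$ a pseudoeffective and $\alpha$ a nef
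class. If $\xi$, $\xi+\eps$, $\xi+\alpha$ and $\xi+\eps+\alpha$ have norm at
most $R$, then}
\begin{equation}\label{second}
\Delta_\eps\Delta_\alpha\ph(\xi)\ \ge\
-n!\,c_n\,R^{n-2}\,(\eps\cdot\alpha\cdot H^{n-2}).
\end{equation}

\medskip\noindent
\textbf{Claim C} (From one-sided to two-sided bounds).
{\em A function on $\NS$ which is positively homogeneous of degree $n$, and
satisfies estimates of the form \eqref{lip} and \eqref{second}, satisfies the
conclusion of Theorem \ref{main}.}

\medskip
Claim A follows from Proposition \ref{limit}, and Claim C is a special case of
Proposition \ref{formal}. Neither proposition uses the results of this
section. Claim B is Proposition \ref{claimB}.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{known}, $\ph$ is homogeneous of degree $n$ and satisfies an
estimate of the form \eqref{lip}. By Claim B it satisfies \eqref{second}.
Hence Claim C applies.
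\end{proof}

\subsection{Second differences in pseudoeffective and nef directions}

We pass from the basic estimate to its asymptotic form by summing over a grid.

\begin{proposition}\label{claimB}
The inequality \eqref{second} holds for all $\xi,\eps,\alpha,R$ as in Claim B.
\end{proposition}

\begin{proof}
Since $(\eps\cdot\alpha\cdot H^{n-2})\ge0$, we may take $R$ to be the largest
of the four norms. Both sides of \eqref{second} are then continuous and
homogeneous of degree $n$ in the triple $(\xi,\eps,\alpha)$. We may thus
assume that the three classes are rational, with $\eps$ big and $\alpha$
ample. After multiplying them by a common integer, they are represented by a
divisor $D$, a nonzero effective divisor $E$ and a very ample divisor $A$.

For $m\ge1$ we have the telescoping sum
\[
\Delta_{mE}\Delta_{mA}\varphi(mD)
=\sum_{s=0}^{m-1}\sum_{t=0}^{m-1}\Delta_E\Delta_A\varphi(mD+sE+tA).
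\]
By convexity of the norm, $\norm{mD+sE+tA}\le mR$ for $0\le s,t\le m$. For
large $m$, Proposition \ref{basic} with $r=mR$ gives
\[
\Delta_{mE}\Delta_{mA}\varphi(mD)\ \ge\
-c_n\,(E\cdot A\cdot H^{n-2})\,R^{n-2}m^n-C_{E,A}\,R^{n-3}m^{n-1}.
\]
Divide by $m^n/n!$ and let $m\to\infty$. Each of the four terms on the left
converges by Claim A, and the term involving $C_{E,A}$ tends to zero.
\end{proof}

\subsection{The differential and restriction to divisors}

At a big divisor, the differential computes the leading term of the error in
\eqref{perturb}.

\begin{theorem}[First order perturbations]\label{first}
Let $D$ be a big divisor and $M$ an arbitrary divisor on $X$. Then
\[
\varphi(mD+M)-\varphi(mD)=d\ph_D(M)\,\frac{m^{n-1}}{n!}+o(m^{n-1}).
\]
\end{theorem}

\begin{proof}
Write $M\sim E_1-E_2$ with $E_1,E_2$ effective and nonzero. The left-hand side
equals $\Delta_{E_1}\varphi(mD-E_2)-\Delta_{E_2}\varphi(mD-E_2)$. So it is
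enough to prove that
\begin{equation}\label{goal}
\frac{n!}{m^{n-1}}\,\Delta_E\varphi(mD+N)\longrightarrow d\ph_D(E)
\end{equation}
for every nonzero effective $E$ and every divisor $N$.

Choose $A$ such that $A$, $A+E$ and $A-E$ are very ample. If $A'$ is one of
these three divisors, Proposition \ref{basic} gives
\[
\Delta_E\varphi(B+A')\ \ge\ \Delta_E\varphi(B)-C_1(1+\norm{B})^{n-2}
\]
for all $B$, with $C_1$ independent of $B$. Fix an integer $l\ge1$. For
$m\ge l$ put $k=\lfloor m/l\rfloor$ and $B_m=mD+N$. If $0\le t<k$, then
$kA\pm tE=(k-t)A+t(A\pm E)$ is a sum of $k$ divisors of the form $A'$. Adding
them one at a time, we find
\[
\Delta_E\varphi(B_m-kA+tE)-C_2km^{n-2}\le\Delta_E\varphi(B_m)
\le\Delta_E\varphi(B_m+kA+tE)+C_2km^{n-2},
\]
with $C_2$ independent of $l$, $m$ and $t$. Averaging over $t$ yields
\[
\frac{\Delta_{kE}\varphi(B_m-kA)}{k}-C_2km^{n-2}\le\Delta_E\varphi(B_m)
\le\frac{\Delta_{kE}\varphi(B_m+kA)}{k}+C_2km^{n-2}.
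\]
The divisor $B_m\pm kA$ differs from $k(lD\pm A)$ by one of the finitely many
divisors $jD+N$, $0\le j<l$. By \eqref{perturb} and Claim A, the lower and
upper limits of the sequence in \eqref{goal} therefore lie between
\[
l\,\Delta_{E/l}\ph(D-A/l)-n!\,C_2/l
\quad\text{and}\quad
l\,\Delta_{E/l}\ph(D+A/l)+n!\,C_2/l.
\]
As $\ph$ is differentiable at $D$, both bounds tend to $d\ph_D(E)$ when
$l\to\infty$.
\end{proof}

\begin{corollary}[Higher restricted volumes]\label{restricted}
Let $E\subset X$ be a reduced and irreducible Cartier divisor. For every big
divisor $D$ and every $i$, the limit
\[
\ha^i(X|E,D)=\lim_{m\to\infty}\frac{h^i(X|E,mD)}{m^{n-1}/(n-1)!}
\]
exists. It depends only on the numerical class of $D$ and extends to a locally
Lipschitz function on $\Bbig(X)$. Moreover,
\[
d\ha^i_D(E)=n\left(\ha^i(X|E,D)+\ha^{i-1}(X|E,D)-\ha^{i-1}(E,D|_E)\right).
\]
\end{corollary}

\begin{proof}
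By \eqref{restr},
\[
h^i(X|E,mD)=h^{\le i}(X,mD)-h^{\le i}(X,mD-E)+h^{\le i-1}(E,mD).
\]
Theorem \ref{first} on $X$ and Proposition \ref{limit} on $E$ show that the
limit exists and that
\[
\ha^i(X|E,D)=\frac1n\,d\ha^{\le i}_D(E)+\ha^{\le i-1}(E,D|_E).
\]
The right-hand side is a locally Lipschitz function of the class of $D$, by
Theorems \ref{main} and \ref{known}. Adding the identities for $i$ and $i-1$
gives the last assertion.
\end{proof}

The next statement refines \cite[Proposition 2.5]{Kur} by one order in $m$.

\begin{corollary}
Let $X$ be smooth, $D$ a big divisor, and $\shf$ a torsion-free coherent
sheaf. Then
\[
h^i(X,\shf(mD))=\rank\shf\cdot h^i(X,mD)
+d\ha^i_D(c_1(\shf))\,\frac{m^{n-1}}{n!}+o(m^{n-1}).
\]
\end{corollary}

\begin{proof}
Let $\theta_m(\shf)$ be the left-hand side minus the first two terms on the
right. It is subadditive in short exact sequences. A torsion-free sheaf of
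rank one embeds in a line bundle with cokernel supported in codimension at
least two. For such a sheaf $\theta_m=o(m^{n-1})$, by Theorem \ref{first}.
Every torsion-free sheaf has a filtration with torsion-free quotients of rank
one, so $\limsup_m\theta_m(\shf)/m^{n-1}\le0$.

Now take an exact sequence $0\to\mathcal K\to\mathcal L\to\shf\to0$, where
$\mathcal L$ is a sum of line bundles. Then $\mathcal K$ is torsion-free and
$\theta_m(\shf)\ge\theta_m(\mathcal L)-\theta_m(\mathcal K)$. Hence
$\liminf_m\theta_m(\shf)/m^{n-1}\ge0$.
\end{proof}

\subsection{Behaviour at arbitrary classes}

Since \eqref{second} holds on the whole N\'eron--Severi space, it also
controls $\ph$ where Theorem \ref{main} does not apply. By a Lipschitz
hypersurface we mean the graph of a Lipschitz function over a hyperplane.

\begin{theorem}\label{everywhere}
Let $\ph$ be one of the functions $\ha^i$ or $\ha^{\le i}$.
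\begin{enumerate}
\item For every $\xi\in\NS$ there are unique linear forms $\gamma^\pm_\xi$
with
\[
\ph(\xi\pm\eps)=\ph(\xi)\pm\gamma^\pm_\xi(\eps)+o(\norm{\eps})
\]
as $\eps\to0$ through pseudoeffective classes.
\item The form $\gamma^+_\xi-\gamma^-_\xi$ is nonnegative on pseudoeffective
classes and vanishes on $\xi$.
\item The function $\ph$ is differentiable at $\xi$ if and only if
$\gamma^+_\xi=\gamma^-_\xi$. The classes where this fails lie in a countable
union of Lipschitz hypersurfaces.
\item The second order distributional derivatives of $\ph$ are Radon measures.
For almost every $\xi$ there is a polynomial $P_\xi$ of degree at most two
with $\ph(\xi+\eta)=P_\xi(\eta)+o(\norm{\eta}^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to work in the open ball $U$ of radius $R$ about the origin. Put
\[
Q(\xi)=\tfrac12\,n!\,c_nR^{n-2}\,(\xi^2\cdot H^{n-2}),\qquad g=\ph+Q.
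\]
By \eqref{second}, $\Delta_\eps\Delta_\alpha g\ge0$ for pseudoeffective $\eps$
and nef $\alpha$, as long as the four points involved lie in $U$.

Fix a basis $\alpha_1,\dots,\alpha_\rho$ of ample classes. The continuous
function $g$ is midpoint convex, hence convex, along lines in the direction
$\alpha_j$. So its right derivative $u_j$ in that direction exists everywhere
on $U$. It is bounded by \eqref{lip}. Dividing
$\Delta_\eps\Delta_{t\alpha_j}g\ge0$ by $t$ and letting $t\to0^+$, we obtain
\begin{equation}\label{mono}
u_j(\xi)\le u_j(\xi')\qquad
\text{if $\xi,\xi'\in U$ and $\xi'-\xi$ is pseudoeffective.}
\end{equation}
Define $u_j^+(\xi)=\inf u_j(\xi+\beta)$ and $u_j^-(\xi)=\sup u_j(\xi-\beta)$,
where $\beta$ runs over the big classes for which the argument lies in $U$. If
$\beta$ is big, so are $\beta\pm\eta$ for all small $\eta$. Hence
\eqref{mono} gives
\begin{equation}\label{limits}
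u_j^-(\xi)\le\liminf_{\eta\to0}u_j(\xi+\eta)
\le\limsup_{\eta\to0}u_j(\xi+\eta)\le u_j^+(\xi).
\end{equation}
In particular $u_j(\xi\pm\beta)\to u_j^\pm(\xi)$ as $\beta\to0$ through big
classes. Let $\lambda^\pm$ be the linear forms with
$\lambda^\pm(\alpha_j)=u_j^\pm(\xi)$, and set
$\gamma^\pm_\xi=\lambda^\pm-dQ_\xi$.

(1) The function $g$ is Lipschitz, so it is differentiable almost everywhere,
with $dg(\alpha_j)=u_j$ at such points. On a convex open set its Lipschitz
constant is the essential supremum of the norm of its differential. It follows
that the Lipschitz constant of $g-\lambda^\pm$ on
\[
\{\,\xi\pm\beta\ :\ \beta\text{ big},\ \norm{\beta}<r\,\}
\]
tends to zero with $r$. The same holds on the closure of this set, which gives
the expansion. The forms are unique because pseudoeffective classes span
$\NS$.

(2) Given a pseudoeffective $\eps$, choose an ample $\alpha$ with
$\alpha-\eps$ ample. For small $t>0$,
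\[
g(\xi+t\alpha+t\eps)-g(\xi+t\alpha)\ \ge\
g(\xi-t\alpha+t\eps)-g(\xi-t\alpha).
\]
By (1) the two sides are $t\lambda^+(\eps)+o(t)$ and $t\lambda^-(\eps)+o(t)$.
Thus $\gamma^+_\xi(\eps)\ge\gamma^-_\xi(\eps)$. At any point $\zeta$ of
differentiability, homogeneity gives $d\ph_\zeta(\zeta)=n\ph(\zeta)$. Letting
such points tend to $\xi$ inside $\xi\pm\Bbig(X)$, we find
$\gamma^+_\xi(\xi)=n\ph(\xi)=\gamma^-_\xi(\xi)$.

(3) Differentiability at $\xi$ clearly forces $\gamma^+_\xi=\gamma^-_\xi$.
Conversely, if the two forms agree, then \eqref{limits} shows that the
argument for (1) applies to full balls about $\xi$. So $\ph$ is differentiable
at $\xi$.

The set where they differ is the union of the sets
$S_{j,q}=\{u_j^-<q<u_j^+\}$ with $q\in\QQ$. Two points $\xi,\xi'$ of $S_{j,q}$
cannot differ by a big class, for if $\xi'-\xi$ were big we would have
\[
q<u_j^+(\xi)\le u_j\left((\xi+\xi')/2\right)\le u_j^-(\xi')<q.
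\]
Choose a hyperplane $W$ complementary to $H$ and write $\xi'-\xi=tH+w$ with
$w\in W$. By the choice of $H$ we must have $|t|\le\norm{w}$. Thus $S_{j,q}$
is the graph of a Lipschitz function on a subset of $W$, and such a function
has a Lipschitz extension to $W$.

(4) The distributions $\partial_{\alpha_j}\partial_{\alpha_k}g$ are limits of
nonnegative difference quotients, so they are positive Radon measures. This
proves the first assertion. By \eqref{mono}, each $u_j$ is nondecreasing in
every coordinate with respect to the basis $\alpha_1,\dots,\alpha_\rho$. A
function of several real variables with this property is Fr\'echet
differentiable almost everywhere \cite{CC}. Let $\xi$ be a point where all
$u_j$ are differentiable. For small $\eta=\sum\eta_j\alpha_j$,
\[
g(\xi+\eta)-g(\xi)=\sum_{j=1}^\rho\int_0^{\eta_j}
u_j(\xi+\eta_1\alpha_1+\dots+\eta_{j-1}\alpha_{j-1}+t\alpha_j)\,dt.
\]
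Inserting the first order expansions of the $u_j$ at $\xi$ gives a polynomial
of degree at most two in $\eta$, with an error $o(\norm{\eta}^2)$.
\end{proof}

\section{Auxiliary results}

We begin with the convergence needed in Claim A. The proof is by reduction
modulo primes, a method which Totaro \cite{Tot} applied to the higher
cohomology of line bundles. The comparison of $F_*\OO_X$ with a sum of line
bundles is modelled on Hilbert--Kunz theory \cite{Mon,Tuc}, and the
discriminant argument which makes it uniform in the prime goes back to
Hochster and Huneke \cite{HH}.

\begin{proposition}\label{limit}
Let $X$ be an irreducible complex projective variety of dimension $n\ge1$, and
$D$ a divisor on $X$. Then $h^i(X,mD)/m^n$ converges for every $i$.
\end{proposition}

\begin{proof}
For curves this follows from Riemann--Roch, so let $n\ge2$. We will find a
constant $C$ such that, for every $m\ge1$ and all primes $p\ge p_0(m)$,
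\begin{equation}\label{frob}
h^i(X,pmD)\ \le\ p^n\left(h^i(X,mD)+Cm^{n-1}\right).
\end{equation}
This suffices. Indeed, fix $m$, and for large $k$ let $p$ be the largest prime
not exceeding $k/m$. The prime number theorem gives $k-pm=o(k)$. By
\eqref{perturb} with $M=D$, we get $h^i(X,kD)=h^i(X,pmD)+o(k^n)$. Hence
\[
\limsup_k\frac{h^i(X,kD)}{k^n}\ \le\ \frac{h^i(X,mD)}{m^n}+\frac Cm,
\]
and it remains to take the lower limit over $m$.

\smallskip
{\em Step 1: a model.} Replacing $H$ by a multiple, assume that $D+H$ is very
ample. Sections $x_0,\dots,x_n$ of $\OO_X(H)$ without common zeros define a
finite surjective map $\pi:X\to\PP^n$, say of degree $d$. For some $l\ge1$
there are sections $b_1,\dots,b_d$ of $\OO_X(lH)$ which form a basis of
$\pi_*\OO_X(lH)$ at the generic point. Their discriminant
$w=\det(\Tr(b_\mu b_\nu))$ is a nonzero form of degree $e=2ld$ in the $x_j$.
Let $W\in|eH|$ be its divisor on $X$.

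Spread these data out over a finitely generated subring $\Lambda\subset\CC$.
After localizing $\Lambda$ we may assume the following. The models of $X$ and
$W$ are projective and flat, the fibres $X_s$ are geometrically integral, the
map $\pi$ is finite, and $H$ and $D+H$ are relatively very ample. On every
fibre the $b_\mu$ form a generic basis, with nonzero discriminant $w$. Below,
$s$ is a closed point of $\Spec\Lambda$, and $p$ is the characteristic of its
finite residue field.

\smallskip
{\em Step 2: a uniform bound on $W$.} Apply Serre vanishing to the projective
bundle of $\OO(H)\oplus\OO(D+H)$ over the model of $W$, whose tautological
bundle is ample. We obtain $k_0$ such that $aH+b(D+H)$ has no higher
cohomology on the model of $W$ when $a\ge k_0$ and $b\ge0$. By flatness and
base change the same holds on every $W_s$. The Euler characteristic on $W_s$
is a polynomial in $(a,b)$ of degree at most $n-1$, independent of $s$. The
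estimate \eqref{koszul} is valid over any field, and with $k=pm+k_0$ it gives
\begin{equation}\label{onW}
h^{i-1}(W_s,pmD+teH)\le C_1(pm)^{n-1}\qquad(1\le t\le p),
\end{equation}
where $C_1$ is independent of $s$, $m$ and $t$.

\smallskip
{\em Step 3: Frobenius.} Let $F$ denote the absolute Frobenius of $X_s$ and of
$\PP^n_s$. As the residue field is perfect, $F_*$ preserves dimensions of
cohomology groups. Sorting monomials by their exponents modulo $p$ shows that
$F_*\OO_{\PP^n_s}$ is a sum of $p^n$ line bundles $\OO(-j)$ with $0\le j\le n$.
Consider the natural map
\[
v:\ \mathcal G=\pi^*F_*\OO_{\PP^n_s}\longrightarrow F_*\OO_{X_s},
\qquad b\otimes c\mapsto b^pc.
\]

We claim that $w$ annihilates its cokernel. Work over a standard affine chart
of $\PP^n_s$, with coordinate ring $S$, and let $S'$ be the coordinate ring of
its preimage. The extension of fraction fields is separable because $w\ne0$,
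so $\Tr(b^p)=\Tr(b)^p$. Thus $b_1^p,\dots,b_d^p$ is again a basis, with
discriminant $w^p$. Since $S$ is normal, $\Tr(S')\subseteq S$, and Cramer's
rule gives $w^pS'\subseteq\sum_\mu Sb_\mu^p$. As $w$ acts on $F_*\OO_{X_s}$ by
multiplication with $w^p$, the claim follows.

The source and target of $v$ both have rank $p^n$, and $\mathcal G$ is locally
free. Hence $v$ is injective, and multiplication by $w$ factors as
\[
F_*\OO_{X_s}\longrightarrow\mathcal G(eH)\longrightarrow(F_*\OO_{X_s})(eH).
\]
Twist by $mD$ and use the projection formula. We see that the map
\[
w^p:\ H^i(X_s,pmD)\longrightarrow H^i(X_s,pmD+peH)
\]
has rank at most $h^i(X_s,\mathcal G(mD+eH))$. This map is a composite of $p$
multiplications by $w$, whose kernels are bounded by \eqref{onW}. Therefore
\begin{equation}\label{special}
h^i(X_s,pmD)\ \le\
p^n\max_{0\le j\le n}h^i(X_s,mD+(e-j)H)+C_1p^nm^{n-1}.
\end{equation}

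\smallskip
{\em Step 4: return to characteristic zero.} Fix $m$. Over a nonempty open
subset of $\Spec\Lambda$, the $n+1$ dimensions on the right of \eqref{special}
equal the corresponding dimensions on $X$. By \eqref{perturb} these are at
most $h^i(X,mD)+C_2m^{n-1}$, with $C_2$ independent of $m$. The open subset
contains a closed point of characteristic $p$ for all but finitely many primes
$p$. Finally $h^i(X,pmD)\le h^i(X_s,pmD)$ by semicontinuity. This proves
\eqref{frob} with $C=C_1+C_2$.
\end{proof}

The last result gives Claim C when $\mathcal A$ is the ample cone and
$\mathcal B$ the big cone, because $(\eps\cdot\alpha\cdot H^{n-2})$ is at most
a constant times $\norm{\eps}\norm{\alpha}$.

\begin{proposition}\label{formal}
Let $V$ be a finite-dimensional normed real vector space, and let
$\mathcal A\subseteq\mathcal B$ be nonempty open convex cones in $V$ with
$0\notin\mathcal B$. Let $f:V\to\RR$ be positively homogeneous of degree
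$n\ge2$. Suppose that there is a constant $K$ such that
\[
|\Delta_\eta f(\xi)|\le KR^{n-1}\norm{\eta}
\qquad\text{and}\qquad
\Delta_\eps\Delta_\alpha f(\xi)\ge-KR^{n-2}\norm{\eps}\norm{\alpha}
\]
for all $\xi,\eta\in V$, $\eps\in\overline{\mathcal B}$ and
$\alpha\in\mathcal A$, whenever the points at which $f$ is evaluated have norm
at most $R$. Then $f$ is continuously differentiable on $\mathcal B$, and
there is a constant $C$ with
\[
\norm{df_{\xi+\eta}-df_\xi}\le
C\,\frac{\norm{\xi}^{n-1}}{\delta(\xi)}\,\norm{\eta}
\]
for $\xi\in\mathcal B$ and $\norm{\eta}<\delta(\xi)$. Here $\delta(\xi)$ is
the distance from $\xi$ to $V\setminus\mathcal B$.
\end{proposition}

\begin{proof}
Fix $\alpha\in\mathcal A$ of norm one. Taking both increments equal to a
positive multiple of $\alpha$, we see that
$t\mapsto f(\xi+t\alpha)+\frac12KR^{n-2}t^2$ is convex as long as
$\norm{\xi+t\alpha}\le R$. So the right derivative
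\[
u(\xi)=\lim_{t\to0^+}\frac{f(\xi+t\alpha)-f(\xi)}{t}
\]
exists at every $\xi\in V$. It is homogeneous of degree $n-1$, and
$|u(\xi)|\le K\norm{\xi}^{n-1}$. Applying the second hypothesis to $\eps$ and
$t\alpha$, dividing by $t$ and letting $t\to0^+$, we get
\begin{equation}\label{almost}
u(\xi+\eps)\ \ge\
u(\xi)-K\max\{\norm{\xi},\norm{\xi+\eps}\}^{n-2}\norm{\eps}
\qquad(\eps\in\overline{\mathcal B}).
\end{equation}

Now let $\xi\in\mathcal B$ and $0<\norm{\eta}<\delta(\xi)$, and put
$t=\norm{\eta}/\delta(\xi)<1$. The closed ball of radius $\delta(\xi)$ about
$\xi$ lies in $\overline{\mathcal B}$, so $t\xi\pm\eta\in\overline{\mathcal B}$.
Since $0\notin\mathcal B$, we have $\delta(\xi)\le\norm{\xi}$, and these two
vectors have norm at most $2t\norm{\xi}$. They are the successive differences
of the three points
\[
(1-t)\xi,\qquad \xi+\eta,\qquad (1+t)\xi,
\]
which have norm at most $2\norm{\xi}$. Two applications of \eqref{almost},
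together with homogeneity, give
\[
(1-t)^{n-1}u(\xi)-2^{n-1}Kt\norm{\xi}^{n-1}\ \le\ u(\xi+\eta)\ \le\
(1+t)^{n-1}u(\xi)+2^{n-1}Kt\norm{\xi}^{n-1}.
\]
As $|(1\pm t)^{n-1}-1|\le2^{n-1}t$, we conclude that
\begin{equation}\label{final}
|u(\xi+\eta)-u(\xi)|\ \le\
2^nK\,\frac{\norm{\xi}^{n-1}}{\delta(\xi)}\,\norm{\eta}.
\end{equation}

In particular $u$ is continuous on $\mathcal B$. A Lipschitz function of one
variable is the integral of its right derivative, so $u$ is the two-sided
derivative of $f$ in the direction $\alpha$ on $\mathcal B$. Let $\alpha$ run
through a basis of $V$ consisting of unit vectors in $\mathcal A$. All the
corresponding partial derivatives of $f$ are continuous on $\mathcal B$ and
satisfy \eqref{final}, which proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u aun, Th.~Peternell,
{\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of
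negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013), 201--248.

\bibitem{BFJ}
S.~Boucksom, C.~Favre, M.~Jonsson,
{\em Differentiability of volumes of divisors and a problem of Teissier},
J. Algebraic Geom. {\bf 18} (2009), 279--308.

\bibitem{BGJKM}
J.~I.~Burgos Gil, W.~Gubler, P.~Jell, K.~K\"unnemann, F.~Martin,
{\em Differentiability of non-archimedean volumes and non-archimedean
Monge--Amp\`ere equations} (with an appendix by R.~Lazarsfeld),
Algebr. Geom. {\bf 7} (2020), 113--152.

\bibitem{CT}
J.~Cao, V.~Tosatti,
{\em Regularity of the volume function}, preprint.

\bibitem{CC}
Y.~Chabrillac, J.-P.~Crouzeix,
{\em Continuity and differentiability properties of monotone real functions of
several real variables}, Math. Programming Stud. {\bf 30} (1987), 1--16.

\bibitem{Dem}
J.-P.~Demailly,
{\em Holomorphic Morse inequalities and asymptotic cohomology groups: a
tribute to Bernhard Riemann}, Milan J. Math. {\bf 78} (2010), 265--277.

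\bibitem{HKP}
M.~Hering, A.~K\"uronya, S.~Payne,
{\em Asymptotic cohomological functions of toric divisors},
Adv. Math. {\bf 207} (2006), 634--645.

\bibitem{HH}
M.~Hochster, C.~Huneke,
{\em Tight closure, invariant theory, and the Brian\c con--Skoda theorem},
J. Amer. Math. Soc. {\bf 3} (1990), 31--116.

\bibitem{Kle}
S.~Kleiman,
{\em Toward a numerical theory of ampleness},
Ann. of Math. {\bf 84} (1966), 293--344.

\bibitem{Kur}
A.~K\"uronya,
{\em Asymptotic cohomological functions on projective varieties},
Amer. J. Math. {\bf 128} (2006), 1475--1519. Statements are numbered as in
arXiv:math/0501491.

\bibitem{Laz}
R.~Lazarsfeld,
{\em Positivity in Algebraic Geometry I}, Springer, Berlin, 2004.

\bibitem{LM}
R.~Lazarsfeld, M.~Musta\c t\u a,
{\em Convex bodies associated to linear series},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.

\bibitem{Li}
W.~Li,
{\em Asymptotic cohomological functions and volumes on proper schemes},
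arXiv:2607.09021.

\bibitem{Mon}
P.~Monsky,
{\em The Hilbert--Kunz function}, Math. Ann. {\bf 263} (1983), 43--49.

\bibitem{Tos}
V.~Tosatti,
{\em Transcendental Morse inequality on K\"ahler manifolds},
arXiv:2608.30153.

\bibitem{Tot}
B.~Totaro,
{\em Line bundles with partially vanishing cohomology},
J. Eur. Math. Soc. {\bf 15} (2013), 731--754.

\bibitem{Tuc}
K.~Tucker,
{\em $F$-signature exists}, Invent. Math. {\bf 190} (2012), 743--765.

\end{thebibliography}

\end{document}
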